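\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\s}{{\mathbb S}}
\newcommand{\CC}{{\mathcal C}}

\begin{document}
\title{Boundedness of symplectic four-orbifolds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a symplectic version of Alexeev's boundedness theorem for surfaces with quotient singularities. For a closed symplectic four-orbifold whose symplectic class is the canonical class, the orders of the isotropy groups are bounded in terms of $K^2$ and $b_2^+$. For bounded $b_2^+$, the numbers $K^2$ satisfy the descending chain condition. It follows that only finitely many of the rational homology balls $B_{p,q}$ embed in canonically polarized symplectic four-manifolds with $b_2^+=1$, for example in surfaces of general type with $p_g=0$. This is the case left open by a theorem of Evans and Smith. The main step is to find a $J$-holomorphic ruling of controlled degree on the resolution, for a $J$ which is generic only away from the singular set.
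\end{abstract}

\section{Introduction}

Boundedness is the property that makes the compactified moduli space of surfaces of general type a space of finite type. A surface of general type can degenerate to a singular surface with ample canonical class (cf. \cite{KSB}), and there are infinitely many candidates for the singularities. Alexeev \cite{A} proved that only finitely many of them occur once $K^2$ is fixed. He also proved that the possible values of $K^2$, which for singular surfaces are rational numbers, contain no strictly decreasing sequence (see also \cite{AM}).

For quotient singularities both statements make sense in symplectic topology. We call a closed, connected, effective symplectic four-orbifold $(X,\omega)$ \emph{canonically polarized} if $[\omega]=K_X$ in $H^2(X;\R)$, where $K_X$ is the orbifold canonical class. Its \emph{volume} is $K_X^2>0$. Every minimal complex surface of general type carries a canonical symplectic form of this kind (cf. \cite{Ca}).

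The symplectic boundedness problem has been studied mainly for the Wahl singularities $\frac{1}{p^2}(1,pq-1)$. The Milnor fiber of such a singularity is a rational homology ball $B_{p,q}$. An embedded $B_{p,q}$ can be replaced by the singular point without changing $K^2$, so one is asking which $B_{p,q}$ embed symplectically in a canonically polarized four-manifold $M$. Building on work of Khodorovskiy \cite{Kh}, Evans and Smith \cite{ES1} showed that if $b_2^+(M)>1$, then the continued fraction of $p^2/(pq-1)$ has length at most $4K_M^2+7$. Rana and Urz\'ua \cite{RU} found optimal bounds for algebraic degenerations whose minimal resolution is not rational. In both cases the bound comes from the effectivity of a multiple of the canonical class of the resolution. When $b_2^+=1$ the resolution may be rational, as it is in the construction of Lee and Park \cite{LP}, and to our knowledge no general symplectic bound was known.

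In this paper we prove boundedness for every value of $b_2^+$ and for all quotient singularities, isolated or not.

\begin{theorem}\label{t:main}
Given $v>0$ and $b\geq 1$, there is an integer $N$ with the following property. If $X$ is a canonically polarized symplectic four-orbifold with $K_X^2=v$ and $b_2^+(X)\leq b$, then every isotropy group of $X$ has order at most $N$, and the singular set of $X$ is a union of at most $N$ points and $N$ irreducible surfaces.
\end{theorem}

One cannot replace $K_X^2=v$ by $K_X^2\leq v$. The product of a fixed hyperbolic surface with the orbifold sphere of signature $(2,3,m)$, $m\geq 7$, has bounded volume and unbounded isotropy. In this example the volumes increase with $m$, as the next theorem predicts.

\begin{theorem}\label{t:dcc}
For every $b$, the set of volumes of canonically polarized symplectic four-orbifolds with $b_2^+\leq b$ contains no infinite strictly decreasing sequence.
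\end{theorem}

For the embedding problem we obtain the following answer.

\begin{theorem}\label{t:balls}
Let $\Gamma\subset U(2)$ be a finite group acting freely on $\s^3$, and let $W$ be a Liouville domain whose boundary is $\s^3/\Gamma$ with its standard contact structure. If $W$ embeds symplectically in a canonically polarized four-manifold $M$, then $|\Gamma|$ is bounded in terms of $K_M^2$ and $b_2^+(M)$. In particular, there is an absolute constant $p_0$ such that no $B_{p,q}$ with $p>p_0$ embeds symplectically in a canonically polarized four-manifold with $b_2^+=1$.
\end{theorem}

Together with \cite{ES1}, this has the following corollary.

\vspace{1.5mm}
{\it If $B_{p,q}$ embeds symplectically in a canonically polarized four-manifold $M$, then $p$ is bounded in terms of $K_M^2$ alone.}
\vspace{1.5mm}

The condition $[\omega]=K_M$ is needed. Infinitely many $B_{p,q}$ embed in $\C\P^2$ (cf. \cite{ES2}), and Evans and Urz\'ua \cite{EU} showed that the same happens for certain other symplectic forms on surfaces of general type. Our proofs end with a well-quasi-ordering argument and do not compute the constants.

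\begin{question}
(i) What is the smallest possible value of $p_0$? (ii) Does Theorem \ref{t:dcc} hold with no bound on $b_2^+$?
\end{question}

We turn to the method. Alexeev's theorem cannot be applied directly, since a configuration of symplectic surfaces need not be realizable by complex curves, even in a rational four-manifold. Our generic choice of $J$ follows the approach of Chen \cite{C1} to cyclic actions on Hirzebruch surfaces. There $J$ is generic only among invariant structures, so that very negative curves cannot be avoided. Chen shows that a $J$-holomorphic ruling exists in spite of them (Lemmas 2.3 and 2.4 of \cite{C1}), and he then relates the self-intersection of its negative section to the local weights of the action. A ruling also exists for an arbitrary orbifold with rational or ruled resolution. We choose a ruling of minimal degree, bound the curves which are transverse to it, and deduce a bound on the local weights. The key estimate, Lemma \ref{l:rational}, says that the degree of this ruling is comparable to the square root of the volume.

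The outline of the remaining argument is to bound the pair up to blow-ups, to reduce to toric blow-ups, and to compare volumes. It is due to Alexeev \cite{A} and Hacon--McKernan--Xu \cite{HMX1,HMX2}. We give a version of it that uses intersection numbers only. The use of reduced bases and of classes of minimal area follows \cite{LL2,Z,CLW}, and Lemma \ref{l:vertical} is close to the descriptions of homology classes in \cite{C3}. For the resolution of symplectic four-orbifolds see \cite{C2}, and for recent results on special orbifolds with $b_2=1$ see \cite{C4,JP}.

Section 2 constructs the resolution and formulates boundedness up to blow-ups as Proposition \ref{p:bounded}. This is proved in Section 3 when the resolution is neither rational nor ruled, and in Section 4 otherwise. Section 5 compares volumes, and Section 6 contains the proofs of the three theorems.

Throughout, a \emph{curve} is a closed, reduced, irreducible $J$-holomorphic curve. We use one symbol for a curve, its homology class modulo torsion, and the Poincar\'e dual class. A class is \emph{effective} if it is a possibly empty sum of curves, and \emph{nef} if it is nonnegative on all curves.

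\section{Preliminary lemmas}

Let $(X,\omega)$ be canonically polarized, of volume $v$.

\begin{lemma}\label{l:resolution}
There are a closed symplectic four-manifold $(Y,\Omega)$ with canonical class $K$, a compatible almost complex structure $J$, and a map $\pi:Y\to X$ with the following properties.
\begin{enumerate}
\item Over the regular part of $X$, $\pi$ is a diffeomorphism. Near its singular set, $X$ is a complex orbifold and $\pi$ is the minimal resolution of the underlying normal surface. The curves contracted by $\pi$, called \emph{resolution spheres}, are embedded spheres of square at most $-2$. Their dual graph is a forest and their intersection matrix is negative definite. Moreover $b_2^+(Y)=b_2^+(X)$.
\item The class $L=\pi^*K_X$ has $L^2=v$ and $L=K+B$, where $B=\sum\beta(D)D$ and $0<\beta(D)<1$. Each component $D$ of $B$ is a resolution sphere or a \emph{branch curve}, i.e., the proper transform of a surface with generic isotropy $\Z_m$, $m\geq2$. In the latter case $\beta(D)=1-1/m$.
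\item $L\cdot C=0$ for resolution spheres, and $L\cdot C>0$ for all other curves.
\item There is a point $y_0\in Y$ such that every rational curve $C$ through $y_0$ has $K\cdot C\leq-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In an equivariant Darboux chart the isotropy group lies in $U(2)$, and the singular set is the origin or a union of complex lines, the mirrors. Call a point \emph{special} if it is isolated in the singular set or lies on two mirrors. There are finitely many such points. Choose a compatible $J_0$ which is standard in Darboux charts about them.

The normal bundle of a mirror $\Sigma$, with its normal Levi-Civita connection, is a holomorphic Hermitian line bundle. Near the zero section its total space has the K\"ahler form $\omega|_\Sigma+\frac{i}{2}\partial\bar\partial|\xi|^2$, where $\xi$ is the fiber variable. Transport this structure by the exponential map. The construction is natural under changes of charts and gives the standard structure near special points. We thus obtain a K\"ahler structure near the singular set whose form agrees with $\omega$ along that set and near the special points. By the equivariant Moser argument, we may assume that the form is $\omega$. Extend the complex structure to a compatible $J$ on $X$, integrable on a neighborhood $U$ of the singular set, and let $Y$ be the minimal resolution. The properties in (1) are standard for quotient singularities.

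We next construct $\Omega$, by the smoothing method of Varouchas \cite{V}. Invariant K\"ahler potentials descend to continuous functions. Hence $\omega$ defines a closed positive $(1,1)$-current on $\pi^{-1}(U)$ with continuous potentials, smooth off the preimage $D_0$ of the singular set. Locally it dominates a positive multiple of the Euclidean form pulled back by an embedding of $U$. The curvature of a relatively ample exceptional divisor gives a closed $(1,1)$-form $\theta$ which has compact support in $\pi^{-1}(U)$ and is positive near the resolution spheres. For small $\delta>0$ the current $\omega+\delta\theta$ is strictly positive. Write it as $\theta_0+i\partial\bar\partial u$, with $\theta_0$ smooth and $u$ continuous.

Let $\chi$ be a cutoff function equal to $1$ near $D_0$, and take $\eta>0$ so small that $u_1=u+\eta(1-2\chi)$ also defines a strictly positive current. By Richberg's theorem (cf. \cite{R,D}) there is a smooth $u_2$ with $\theta_0+i\partial\bar\partial u_2>0$ and $|u_2-u|<\eta/2$. A regularized maximum of $u_1$ and $u_2$ equals $u_2$ near $D_0$ and $u+\eta$ off the support of $\chi$. It defines a K\"ahler form, which extends by $\omega$ to the required $\Omega$.

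Now choose $y_0$ away from the closure of $U$ and perturb $J$ in a small ball about it. Every curve through $y_0$ enters the ball. So for a generic perturbation the simple spheres through $y_0$ in a class $C$ form a manifold of dimension $-2K\cdot C-4$ (cf. \cite{McS}, Chapter 3). This proves (4).

Comparing local pluricanonical forms on $Y$ and in the charts gives $L=K+B$, with the stated coefficients on branch curves. The coefficients of resolution spheres are less than $1$ by \cite{KM}, Proposition 5.20. They are nonnegative because the resolution is minimal, and we omit those that vanish. Finally, $L\cdot C$ is the $\omega$-area of $\pi(C)$, which gives (3).
\end{proof}

Let $\Lambda=H_2(Y;\Z)/\mathrm{torsion}$. We shall use the following known facts.
\begin{itemize}
\item[(F1)] Distinct curves have nonnegative intersection number. A curve of geometric genus $h$ satisfies $C^2+K\cdot C\geq 2h-2$ (cf. \cite{McS}).
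\item[(F2)] If $Y$ is neither rational nor ruled, then $2K$ is effective. If $Y$ is rational, $A\in\Lambda$, $A^2\geq K\cdot A$, and $K-A$ is not effective, then $A$ is effective. These follow from Taubes' theorem and the wall-crossing formula (cf. \cite{T,Liu,LL1,LL2}; see also the proof of Theorem 1.0 in \cite{C1}).
\item[(F3)] The class of a symplectic $(-1)$-sphere is effective. The class of a symplectic sphere of square $0$ is represented by a stable curve of genus $0$ through any given point (cf. \cite{McD}).
\end{itemize}

If $D$ is a resolution sphere with $D^2=-k$, then $0=L\cdot D\geq k-2-k\beta(D)$, so that
\begin{equation}\label{e:beta}
1-\beta(D)\leq 2/|D^2|.
\end{equation}
We call a component of $B$ \emph{light} if it is a resolution sphere of square $-2$, and \emph{heavy} otherwise. Heavy components have $\beta\geq1/3$.

A \emph{blow-down system} consists of pairwise orthogonal effective classes $e_1,\dots,e_n$ with $e_i^2=K\cdot e_i=-1$, together with curves
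$$
C_i=e_i-\sum_{j\in I_i}e_j,\qquad I_i\subset\{i+1,\dots,n\}.
$$
We require that the components $P_1,\dots,P_r$ of $B$ which are not among the $C_i$ satisfy $P_k\cdot e_j\geq0$ for all $j$. We call these components \emph{principal}. Write $A^0=A+\sum(A\cdot e_i)e_i$ for the projection of $A$ orthogonal to the $e_i$, and put $\lambda_i=L\cdot e_i$. Since $K\cdot e_i<0$, the class $e_i$ is not a sum of resolution spheres. Therefore
\begin{equation}\label{e:lambda}
\lambda_i>0 .
\end{equation}

\begin{proposition}\label{p:bounded}
Fix $V$ and $b$. If $v\leq V$ and $b_2^+(X)\leq b$, then $Y$ has a blow-down system for which the intersection matrix of $K^0,P_1^0,\dots,P_r^0$ belongs to a finite set depending only on $V$ and $b$.
\end{proposition}

From now on ``bounded'' means bounded in terms of $V$ and $b$, and $x\lesssim y$ means that $x$ is at most a bounded multiple of $y$.

\section{Resolutions which are neither rational nor ruled}

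In this section we prove Proposition \ref{p:bounded} when $2K$ is effective.

\begin{lemma}\label{l:contract}
There is a blow-down system such that $K^0$ is nef, $(K^0)^2\geq0$, and $P_k^0\cdot P_l^0\geq0$ for $k\neq l$.
\end{lemma}

\begin{proof}
We contract curves at the level of homology. Suppose that $t$ curves have been chosen, giving orthogonal effective classes $E_1,\dots,E_t$ with $E_i^2=K\cdot E_i=-1$. Let $A'$ denote the projection orthogonal to them. Assume that the chosen curves project to zero, and that every remaining curve has $m_i=C\cdot E_i\geq0$. Then distinct remaining curves have projections with nonnegative intersection, and
$$
(C')^2+K'\cdot C'=C^2+K\cdot C+\sum m_i(m_i-1)\geq-2+\sum m_i(m_i-1).
$$
The class $2K'$ is a sum of projections of remaining curves. So if $K'\cdot C<0$ for some curve $C$, then $(C')^2<0$. This forces $(C')^2=K'\cdot C'=-1$ and $m_i\in\{0,1\}$. We then choose $C$ and set $E_{t+1}=C'=C+\sum m_iE_i$, and the assumptions hold for $t+1$.

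The process stops because $\Lambda$ has finite rank. Numbering the $E_i$ in reverse order gives a blow-down system with $K^0$ nef. Finally, $(K^0)^2=K^0\cdot K\geq0$.
\end{proof}

We have $(K^0)^2=4-4b_1+5b_2^+-(b_2^--n)$. Hence the lattice $\Lambda^0$ orthogonal to the $e_i$ has rank at most $4+6b$. Also
\begin{equation}\label{e:split}
v=(K^0)^2+K^0\cdot B+\sum\lambda_i+L\cdot B,
\end{equation}
and every term is nonnegative.

A light principal curve $Q$ has $0=K\cdot Q=K^0\cdot Q+\sum Q\cdot e_i$. Thus $Q=Q^0$ and $K^0\cdot Q=0$. These curves are linearly independent in $\Lambda^0$, so their number is bounded. Two of them meet at most once. Since $L\cdot Q=0$, the total intersection number of $Q$ with the heavy curves is at most $6$.

Let $P$ be a heavy principal curve. By \eqref{e:split}, $K^0\cdot P\leq3V$ and $L\cdot P\leq3V$. From $\lambda_i=-1+B\cdot e_i\geq-2+\beta(P)\,P\cdot e_i$ we get $P\cdot e_i\leq3(V+2)$. Hence
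$$
K^0\cdot P+\sum_k\beta(P_k)\,P_k^0\cdot P^0=L^0\cdot P^0=L\cdot P+\sum\lambda_i\,P\cdot e_i
$$
is bounded. On the left, only the term with $P_k=P$ can be negative, and $(P^0)^2\geq-2-3V$ by adjunction. Combining this with the previous paragraph, we see that $\sum_k|P_k^0\cdot P^0|$ is bounded for every principal curve $P$.

It remains to bound $r$. Choose among the $P_k^0$ a basis of their span. It has a bounded number of elements, and each is orthogonal to all but a bounded number of the $P_k^0$. So, with a bounded number of exceptions, a principal curve $P$ satisfies $P^0\cdot P_k^0=0$ for all $k$.

Suppose that such a curve also has $K^0\cdot P=0$. Then $L\cdot P=-\sum\lambda_i\,P\cdot e_i$. By \eqref{e:lambda} this gives $P=P^0$ and $L\cdot P=0=P^2$, contrary to Lemma \ref{l:resolution}. So $K^0\cdot P\geq1$ and $P$ is heavy. By \eqref{e:split} there are at most $3V$ such curves. This proves Proposition \ref{p:bounded} in the present case.

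\section{Rational and ruled resolutions}

If $Y=\C\P^2$, we take $n=0$. All components of $B$ are heavy and $B$ has degree $3+\sqrt v$, so Proposition \ref{p:bounded} is clear. Assume from now on that $Y\neq\C\P^2$ is rational or ruled. Then $b_2^+=1$. By the light cone lemma, two nonzero classes of nonnegative square and positive $\Omega$-area have positive intersection, unless they are proportional and isotropic.

We give a class $A$ the \emph{weight} $\alpha(A)=(L\cdot A,[\Omega]\cdot A)\in\R^2$, and order $\R^2$ lexicographically. Every curve has positive weight. We choose the class $F$ of a symplectic sphere of square $0$ as follows.

If $Y$ is a blow-up of an $\s^2$-bundle over a surface of genus $g\geq1$, let $F$ be the fiber class. If $Y=\s^2\times\s^2$, let $F$ be a factor of smaller weight.

If $Y=\C\P^2\#N\overline{\C\P^2}$ with $N\geq1$, there is a basis $H,E_1,\dots,E_N$ with the standard intersection matrix and with $K=-3H+\sum E_i$, such that $E_i$, $H-E_i$ and $H-E_i-E_j$ $(i\neq j)$ are represented by symplectic spheres. These properties persist under permutations of the $E_i$ and reflections in the classes $H-E_i-E_j-E_k$ (cf. \cite{LL1,LL2}). Since $L$ is nef and $L^2>0$, we have $L\cdot(H-E_1)>0$. So $L$ lies in the forward cone, and only finitely many classes $H$ have bounded $L\cdot H$. Choose the basis with $\alpha(H)$ minimal and $\alpha(E_1)\geq\dots\geq\alpha(E_N)$, and put $F=H-E_1$. Set
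$$
H_0=H,\quad H_1=F,\quad H_2=2H-E_1-E_2,\quad H_k=3H-E_1-\dots-E_k\quad(k\geq3).
$$
Then, with $E_k=0$ for $k>N$,
\begin{equation}\label{e:weights}
\alpha(A)=\sum_{k=0}^N(H_k\cdot A)\,\gamma_k,\qquad
\gamma_0=\alpha(H-E_1-E_2-E_3),\quad\gamma_k=\alpha(E_k-E_{k+1}).
\end{equation}
All $\gamma_k\geq0$. For $\gamma_0$ this follows from the minimality of $\alpha(H)$ if $N\geq3$, and from (F3) if $N\leq2$.

\begin{lemma}\label{l:ruling}
The class $F$ is represented by a curve. In particular $F$ is nef.
\end{lemma}

\begin{proof}
Take a stable curve of class $F$ through $y_0$, and let $C$ be a component through $y_0$. Then $K\cdot C\leq-2$, so $C^2\geq0$ and $C$ is nef. It suffices to show that $\alpha(C)\geq\alpha(F)$.

If $g\geq1$, then $F\cdot C=0$ because $C$ is rational, so $C$ is a positive multiple of $F$. On $\s^2\times\s^2$, the class $C$ is a nonnegative combination of the two factors. In the remaining case the light cone lemma gives $H_0\cdot C\geq1$, $H_1\cdot C\geq0$ and $H_2\cdot C\geq1$. For $k\geq3$ we have $H_k\cdot C=-K\cdot C+\sum_{i>k}E_i\cdot C\geq2$. Thus $H_k\cdot C\geq H_k\cdot F$ for all $k$, and \eqref{e:weights} applies.
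\end{proof}

Put $g=0$ when $Y$ is rational. There are orthogonal classes $e_1,\dots,e_n$ such that $e_i$ and $F-e_i$ are represented by symplectic $(-1)$-spheres, and $F,e_1,\dots,e_n$ is a basis of $F^\perp\subset\Lambda$. Replacing $e_i$ by $F-e_i$ where necessary, we arrange that
$$
\tfrac12\alpha(F)\geq\alpha(e_1)\geq\dots\geq\alpha(e_n)>0.
$$
For $\C\P^2\#N\overline{\C\P^2}$ we can take $e_1\in\{E_2,F-E_2\}$ and $e_i=E_{i+1}$ for $i\geq2$, because $\gamma_0\geq0$. Let $S\in\frac12\Lambda$ be the class with $S^2=S\cdot e_i=0$ and $S\cdot F=1$. Then
$$
K=-2S+(2g-2)F+\sum e_i,\qquad L=\varepsilon S+\sigma F-\sum\lambda_ie_i,
$$
where $\varepsilon=L\cdot F>0$, $\sigma=L\cdot S$ and $0<\lambda_i\leq\varepsilon/2$. We write a curve as $C=uS+sF-\sum m_ie_i$. It is \emph{horizontal} if $u>0$ and \emph{vertical} if $u=0$.

\begin{lemma}\label{l:vertical}
A horizontal curve has $0\leq m_i\leq u$. A vertical curve has class $F-\sum_{j\in I}e_j$, or $e_i-\sum_{j\in I}e_j$ with $I\subset\{i+1,\dots,n\}$. For each $i$ there is exactly one curve $C_i$ of the second kind. Consequently the $e_i$ and $C_i$ form a blow-down system.
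\end{lemma}

\begin{proof}
The classes $e_i$ and $F-e_i$ are sums of vertical curves, which proves the first claim. For a vertical curve $s$ is an integer, and adjunction reads $s+\frac12\sum m_i(m_i-1)\leq1$. Hence $\sum_{m_i<0}|m_i|\leq1-s$, and $0<\alpha(C)\leq\frac12(s+1)\alpha(F)$. So $s\in\{0,1\}$. If $s=1$, all $m_i$ are $0$ or $1$. If $s=0$, exactly one $m_i$ is $-1$ and the others are $0$ or $1$. In this case $\alpha(C)>0$ shows that $m_j=1$ only for $j>i$.

Since $S\cdot e_i=0$, an effective representative of $e_i$ consists of curves of the second kind. One of them meets $e_i$ negatively, and so has leading term $e_i$. Two distinct curves with this leading term would have negative intersection.
\end{proof}

We have $v=2\varepsilon\sigma-\sum\lambda_i^2$, so $\sigma>0$. Since $L\cdot B\geq0$, we also have $K\cdot L\leq v$, that is,
\begin{equation}\label{e:sum}
\sum\lambda_i\leq v+2\sigma-(2g-2)\varepsilon .
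\end{equation}
Together with $\lambda_i\leq\varepsilon/2$ this gives
\begin{equation}\label{e:vol}
(1+\varepsilon/2)\,v\geq\varepsilon\sigma+(g-1)\varepsilon^2 .
\end{equation}
We recall Hurwitz's estimates for a finite sum $t=\sum(1-1/m_k)$ with $m_k\in\{2,3,\dots,\infty\}$. If $t>0$ then $t\geq\frac12$, if $t>1$ then $t\geq\frac76$, and if $t>2$ then $t\geq2+\frac1{42}$.

\begin{lemma}\label{l:irrational}
If $g\geq1$, then $g$ is bounded, $\sqrt v\lesssim\varepsilon\lesssim\sqrt v$, and $\sigma\lesssim\sqrt v$.
\end{lemma}

\begin{proof}
A horizontal curve maps to the base with degree $u$. By Kneser's inequality its geometric genus is at least $1+u(g-1)$, so adjunction gives
\begin{equation}\label{e:kneser}
2(u-1)s\geq\sum m_i(m_i-1).
\end{equation}
Resolution spheres are vertical, so $\varepsilon=-2+\sum\beta(D)u(D)\geq1/42$. We claim that $\sigma=2g-2+\sum\beta(D)s(D)$ is at least $1/12$.

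Suppose that a component $D_1$ of $B$ has $s(D_1)<0$. Then $D_1$ is horizontal, and $u(D_1)=1$ by \eqref{e:kneser}. For any other horizontal $D$, the inequality $D\cdot D_1\geq0$ gives $s(D)\geq u(D)|s(D_1)|$. The sum $t=\sum_{D\neq D_1}\beta(D)u(D)$ exceeds $1$, so $t\geq7/6$. Hence $\sigma\geq|s(D_1)|(t-1)\geq1/12$.

Suppose instead that all $s(D)\geq0$ and that $\sigma<1/12$. Then $g=1$, and every component with $s>0$ is light. As $\sigma>0$, there is such a component, say $Q=F-e_i-e_l$. The horizontal components have $s=0$. By \eqref{e:kneser} and positivity of intersections, their total intersection number with any $e_j$ is at most $1$. Their total degree is at least $3$, so one of them meets $Q$. Then $0=L\cdot Q\geq-2\beta(Q)+\frac12$, and $\sigma\geq1/4$. This contradiction proves the claim.

Now \eqref{e:vol} gives $v\geq1/510$ and bounds $\sigma$ and $g$. By \eqref{e:sum}, $2\varepsilon\sigma\leq v+(v+2\sigma)^2$, which bounds $\varepsilon$.
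\end{proof}

In the rational case resolution spheres can be horizontal, and their coefficients are not of the form $1-1/m$. The next lemma controls the resulting error.

\begin{lemma}\label{l:bessel}
(1) If $A^2\geq0$, then $\sum(A\cdot D)^2/|D^2|\leq2(L\cdot A)^2/v$, where $D$ runs over the resolution spheres.

(2) If $A\in\Lambda$ is nonzero and nef, $A^2=0$, and $K\cdot A\in\{0,-2\}$, then $L\cdot A\gtrsim\sqrt v$ whenever $A$ is effective.
\end{lemma}

\begin{proof}
(1) The dual graph is a forest, so the resolution spheres split into two orthogonal families in the negative definite space $L^\perp$. The projection of $A$ to $L^\perp$ has square $A^2-(L\cdot A)^2/v$. Apply Bessel's inequality to each family.

(2) Put $x=L\cdot A$, which is positive by the light cone lemma. Let $B^+$ be obtained from $B$ by raising the coefficients of its resolution spheres to $1$. Then $(K+B^+)\cdot A\geq x>0$, so $(K+B^+)\cdot A\geq1/42$ by Hurwitz's estimates. By \eqref{e:beta} and part (1),
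$$
\frac1{42}\leq x+\sum_D\frac{2\,A\cdot D}{|D^2|}\leq x+\frac{4x^2}{v}\leq\sqrt V\,\frac{x}{\sqrt v}+4\Big(\frac{x}{\sqrt v}\Big)^2 .\qedhere
$$
\end{proof}

\begin{lemma}\label{l:rational}
If $g=0$, then $\sqrt v\lesssim\varepsilon\lesssim\sqrt v$ and $\sigma\lesssim\sqrt v$.
\end{lemma}

\begin{proof}
The lower bound for $\varepsilon$ is Lemma \ref{l:bessel}(2). By \eqref{e:vol}, $\sigma\leq\varepsilon+v/\varepsilon+v/2$. So it suffices to prove that $\varepsilon\lesssim\sqrt v$. On $\s^2\times\s^2$ we have $v=2\varepsilon\sigma\geq2\varepsilon^2$.

Otherwise $L=\sum c_kH_k$, where $c_k\geq0$ is the first coordinate of $\gamma_k$. Put
$$
\ell_i=L\cdot E_i,\qquad R=\sum_{k\leq8}c_kH_k,\qquad\rho=\sum_{k\leq8,\ k\neq1}c_k .
$$
For $j,k\leq8$ we have $H_j\cdot H_k\geq0$, and $H_j\cdot H_k\geq1$ if $j,k\neq1$. Hence $R^2\geq\rho^2$. Also $\varepsilon\leq2\rho+2\ell_9$. If $N\leq8$, then $L=R$ and $\ell_9=0$, and we are done.

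Let $N\geq9$, and put $\Phi=H_9$ and $\tau=L\cdot\Phi=R\cdot\Phi$. Then $\Phi^2=K\cdot\Phi=0$ and
$$
L=R+\ell_9\Phi-\sum_{i\geq10}\ell_iE_i .
$$
The inequality $K\cdot L\leq v$ now reads $\sum_{i\geq10}\ell_i\leq\tau+v$. Since $v=R^2+2\ell_9\tau-\sum_{i\geq10}\ell_i^2$, we obtain
\begin{equation}\label{e:two}
v\geq\rho^2+\ell_9(\tau-v)\qquad\text{and}\qquad v\geq2\ell_9\tau-(\tau+v)^2 .
\end{equation}
By the first inequality it is enough to show that $\ell_9\lesssim\sqrt v$. If $\ell_9\leq2\tau$, this follows from $v\geq\ell_9^2/2-\ell_9v$.

Assume that $\ell_9>2\tau$. As $(K-\Phi)\cdot F<0$, the class $\Phi$ is effective by (F2). We claim that it is nef. Suppose that $\Phi\cdot C\leq-1$ for a curve $C$. Then $C$ is a component of $\Phi$, so $u=F\cdot C\leq F\cdot\Phi=2$. By Lemma \ref{l:vertical}, for $i\geq2$ we have $0\leq E_i\cdot C\leq u$ if $u>0$, and $|E_i\cdot C|\leq1$ if $u=0$. Moreover $E_i\cdot C\geq0$ for $i\geq10$. Indeed, otherwise $C$ would be a combination of the $E_j$ with $j\geq10$, and $\Phi\cdot C$ would vanish. The identities
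$$
2H=\Phi-F+E_2+\dots+E_9,\quad H_2=H+F-E_2,\quad H_k=\Phi+E_{k+1}+\dots+E_9\quad(3\leq k\leq8)
$$
give $H\cdot C\leq6$, $H_2\cdot C\leq8$ and $H_k\cdot C\leq2(9-k)$. Thus $H_k\cdot C\leq2H_k\cdot\Phi$ for all $k\leq8$, and so $R\cdot C\leq2\tau$. It follows that $L\cdot C\leq2\tau-\ell_9<0$, which is impossible.

Lemma \ref{l:bessel}(2) now gives $\tau\gtrsim\sqrt v$. If $\tau\geq2v$, the first inequality in \eqref{e:two} gives $\ell_9\tau\leq2v$. If $\tau\leq2v$, the second gives $2\ell_9\tau\leq v+9v^2$. In both cases $\ell_9\lesssim\sqrt v$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{p:bounded} for rational or ruled $Y$}

\vspace{2mm}

By Lemmas \ref{l:irrational} and \ref{l:rational}, there is a bounded integer $k\geq1+2\sigma/\varepsilon$. The integral class $A=2S+kF$ has $A^2>0$ and $L\cdot A\lesssim\sqrt v$, and $K\cdot A$ is bounded.

A horizontal curve satisfies $\varepsilon s+\sigma u\geq L\cdot C\geq0$, so $A\cdot C=2s+ku\geq u\geq1$. A vertical principal curve has $A\cdot C=2$, and $A\cdot C_i=0$ for all $i$. Now $B\cdot A=L\cdot A-K\cdot A$ is bounded, which bounds the sum of $A\cdot P$ over the heavy principal curves. The sum over the light ones is bounded by Lemma \ref{l:bessel}(1). Hence $r$ is bounded, and so are the coordinates $u\in\Z$ and $s\in\frac12\Z$ of the principal curves. Since $g$ is bounded as well, the proposition follows. \qed

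\section{Toric blow-ups and comparison of volumes}

Fix a blow-down system as in Proposition \ref{p:bounded}, and let $\CC=\{P_1,\dots,P_r,C_1,\dots,C_n\}$. For $C\in\CC$ put $a(C)=1-\beta(C)\in(0,1]$, with $\beta(C)=0$ if $C$ is not in $B$. Then
$$
L=K+\sum_{C\in\CC}(1-a(C))\,C,
$$
and $1/a(C)$ is an integer unless $C$ is a resolution sphere. We say that $C$ \emph{passes through} the index $j$ if $C\cdot e_j>0$. Put $P=\sum P_k$ and $\mu_j=P\cdot e_j$. The inequalities $P\cdot C_i\geq0$ and $C_i\cdot C_l\geq0$ say that
\begin{gather}
\mu_i\geq\sum_{j\in I_i}\mu_j,\label{e:prox}\\
\text{if $i<l$ and $I_i\cap I_l\neq\emptyset$, then $l\in I_i$ and $|I_i\cap I_l|=1$.}\label{e:sat}
\end{gather}
The \emph{core} $Z$ consists of the indices $i$ with $\mu_i\geq2$, together with the indices $j$ which have $\mu_j=1$ and lie in $I_i$ for such an $i$.

\begin{lemma}\label{l:core}
(1) The size of $Z$ and the numbers $\mu_i$ are bounded.

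(2) If $l\notin Z$, then $I_l\cap Z=\emptyset$.

(3) If $j\notin Z$, then exactly two curves of $\CC$ pass through $j$, and each has intersection number $1$ with $e_j$.
\end{lemma}

\begin{proof}
(1) By (F1), $-2r\leq P^2+K\cdot P=(P^0)^2+K^0\cdot P^0-\sum\mu_i(\mu_i-1)$. So the last sum is bounded. Now use \eqref{e:prox}.

(2) Let $j\in I_l\cap Z$. If $\mu_j\geq2$, then $\mu_l\geq2$. Otherwise $\mu_j=1$ and $j\in I_i$ with $\mu_i\geq2$. By \eqref{e:sat} we have $l=i$, or $i\in I_l$, or $l\in I_i$. In each case \eqref{e:prox} shows that $l\in Z$.

(3) Since $\mu_j\leq1$, at most one principal curve passes through $j$, with multiplicity one. If $j\in I_i\cap I_l\cap I_k$ with $i<l<k$, then \eqref{e:sat} puts both $j$ and $k$ in $I_i\cap I_l$, which is impossible. If $\mu_j=1$ and $j\in I_i\cap I_l$ with $i<l$, then $l\in I_i$. Then $\mu_i\geq\mu_l+\mu_j\geq2$ and $j\in Z$. So at most two curves pass through $j$. On the other hand, $0<\lambda_j=-1-\beta(C_j)+\sum\beta(C)$, where the sum is over the curves through $j$. As $\beta<1$, there are at least two.
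\end{proof}

Let $\CC_0$ consist of the principal curves and the $C_i$ with $i\in Z$. Write $A^c=A+\sum_{j\notin Z}(A\cdot e_j)e_j$, so that $C_j^c=0$ for $j\notin Z$. An index $\nu\notin Z$ is a \emph{root} if both curves $C,\bar C$ through it lie in $\CC_0$. We fix an order of these two curves. Since $C\cdot\bar C\geq0$, a given pair has at most $C^c\cdot\bar C^c$ roots.

The \emph{type} of $X$ consists of the intersection matrix of the classes $K^c$ and $C^c$ $(C\in\CC_0)$, together with the list of roots and their ordered pairs of curves. By Proposition \ref{p:bounded} and Lemma \ref{l:core}(1), there are finitely many types.

Every primitive vector $w\in\Z_{>0}^2$ is the sum of a unique basis $\{w_1,w_2\}$ of $\Z^2$ with nonnegative entries. We call $w_1,w_2$ the \emph{parents} of $w$. A \emph{tree} is a finite set $T$ of such vectors $w$ whose parents all lie in $T\cup\{(1,0),(0,1)\}$. It defines a regular fan in the positive quadrant.

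\begin{lemma}\label{l:trees}
The indices outside $Z$ are partitioned into families, one for each root $\nu$, and each family is labelled by a tree $T_\nu$. Label the two curves through $\nu$ by $(1,0)$ and $(0,1)$, and label $C_j$ by the label $w$ of $j$. Then:
\begin{enumerate}
\item the curves through $j$ are labelled by the parents of $w$;
\item $C_j$ meets once each of the curves labelled by the neighbors $w_-,w_+$ of $w$ in the fan, and meets no other curve of $\CC$;
\item $w_-+w_+=kw$, where $k=-C_j^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $j\notin Z$ is not a root. Let $l\notin Z$ be the largest index with $j\in I_l$, and let $C$ be the other curve through $j$. In
$$
0\leq C\cdot C_l=C\cdot e_l-\sum_{i\in I_l}C\cdot e_i
$$
all $C\cdot e_i$ are nonnegative, and $C\cdot e_l\leq1$. So $C$ passes through $l$, and $j$ is the only index through which both $C$ and $C_l$ pass. We put $j$ in the family of $l$. Each index is labelled by the sum of the labels of the two curves through it.

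Now start from the projections $A^c$ and restore the classes $e_j$, $j\notin Z$, in increasing order. Restoring $e_j$ lowers by one the squares of the two curves through $j$ and their intersection number, and it adds a curve of square $-1$ which meets each of them once. This is the effect of subdividing the corresponding cone by the sum of its generators. The lemma follows by induction.
\end{proof}

Let $\phi_\nu$ be the function on the quadrant which is linear on the cones of the fan of $T_\nu$ and takes the value $a(C)$ on the label of $C$. Put $\delta\phi_\nu(w)=\phi_\nu(w)-\phi_\nu(w_1)-\phi_\nu(w_2)$. If $j$ has label $w$, then Lemmas \ref{l:core} and \ref{l:trees} give
\begin{equation}\label{e:toric}
L\cdot e_j=\delta\phi_\nu(w),\qquad L\cdot C_j=k\phi_\nu(w)-\phi_\nu(w_-)-\phi_\nu(w_+).
\end{equation}
By the first formula and \eqref{e:lambda}, $\delta\phi_\nu>0$ on $T_\nu$. If $w\notin T_\nu$, then the parents of $w$ lie in one cone of the fan, so $\delta\phi_\nu(w)=0$. By the second formula, $\phi_\nu$ is concave. It is also homogeneous and positive, hence superadditive and increasing in each variable. Therefore
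$$
\Delta_\nu=\{w\in\Z_{\geq0}^2:\phi_\nu(w)<1\}
$$
is a finite Young diagram.

Let $X$ and $X'$ have the same type. We identify their sets $\CC_0$ and their roots, and mark the data of $X'$ by primes. Write $X'\preceq X$ if
$$
\lceil1/a'(C)\rceil\leq\lceil1/a(C)\rceil\ \text{ for all }C\in\CC_0,\qquad\Delta'_\nu\subset\Delta_\nu\ \text{ for all }\nu .
$$
The \emph{numerical class} of $X$ is the intersection matrix of $K$ and the components of $B$, together with the coefficients of these components, up to reordering.

\begin{proposition}\label{p:compare}
If $X'\preceq X$, then $v'\leq v$. If equality holds, then $X$ and $X'$ have the same numerical class.
\end{proposition}

\begin{proof}
Define $\tilde a(C)=a'(C)$ for $C\in\CC_0$, and $\tilde a(C_j)=\phi'_\nu(w)$ if $j$ has label $w\in T_\nu$. Consider on $Y$ the class
$$
\tilde L=K+\sum_{C\in\CC}(1-\tilde a(C))\,C .
$$
The intersection numbers of $\tilde L^c$ with itself and with the classes $C^c$ are those of $L'^c$. The formulas \eqref{e:toric} hold for $\tilde L$, with $\phi'_\nu$ in place of $\phi_\nu$. Hence
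\begin{equation}\label{e:square}
\tilde L^2=(L'^c)^2-\sum_\nu\sum_{w\in T_\nu}\delta\phi'_\nu(w)^2\ \geq\ (L'^c)^2-\sum_\nu\sum_{w\in T'_\nu}\delta\phi'_\nu(w)^2=v',
\end{equation}
with equality only if $T'_\nu\subset T_\nu$ for all $\nu$.

We claim that $\tilde L\cdot C\geq0$ for all $C\in\CC$. For $C\notin\CC_0$ this is the concavity of $\phi'_\nu$. For $C\in\CC_0$, the number $\tilde L\cdot C$ is obtained from $L'^c\cdot C^c$ by subtracting $\delta\phi'_\nu(w)$ for each $\nu$ and each $w\in T_\nu$ which has the label of $C$ as a parent. The same recipe with $T'_\nu$ gives $L'\cdot C$. Since $\delta\phi'_\nu$ is nonnegative and vanishes off $T'_\nu$, we get $\tilde L\cdot C\geq L'\cdot C\geq0$.

Next, let $C\in\CC$ not be a resolution sphere, so that $a(C)=1/m$ for an integer $m$. We claim that $\tilde a(C)\geq a(C)$. For $C\in\CC_0$ this follows from $\lceil1/a'(C)\rceil\leq m$. Otherwise $C$ has a label $w\in T_\nu$, and $\phi_\nu(mw)=1$. Then $mw\notin\Delta_\nu$, so $mw\notin\Delta'_\nu$, and $\phi'_\nu(w)\geq1/m$.

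Write $\sum(\tilde a(C)-a(C))C=W_+-W_-$, where $W_\pm$ have nonnegative coefficients and no common component. This class is $L-\tilde L$. By the last claim $W_-$ is supported on resolution spheres, so
$$
W_-^2\geq W_-\cdot(W_--W_+)=W_-\cdot\tilde L\geq0 .
$$
Negative definiteness gives $W_-=0$. Therefore $v-\tilde L^2=W_+\cdot(L+\tilde L)\geq0$, and $v\geq v'$ by \eqref{e:square}.

Suppose that $v=v'$. Then $W_+\cdot L=W_+\cdot\tilde L=0$. So $W_+$ is supported on resolution spheres and $W_+^2=0$, whence $W_+=0$ and $\tilde a=a$. It follows that $\delta\phi'_\nu=\delta\phi_\nu>0$ on $T_\nu$, so $T_\nu\subset T'_\nu$. Equality in \eqref{e:square} gives the opposite inclusion. Thus $X$ and $X'$ have the same type, the same trees and the same coefficients, and these determine the numerical class.
\end{proof}

\section{Boundedness and embeddings of rational homology balls}

A quasi-ordered set is \emph{well-quasi-ordered} if every infinite sequence in it has terms $x_i\leq x_j$ with $i<j$. The positive integers have this property. By Higman's lemma \cite{H}, so do finite Young diagrams ordered by inclusion, and the property passes to finite products. Since there are finitely many types, we conclude:

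\vspace{1.5mm}
{\it Every infinite sequence of canonically polarized four-orbifolds with bounded volume and bounded $b_2^+$ contains two terms $X_i$, $X_j$ of the same type with $i<j$ and $X_i\preceq X_j$.}
\vspace{3mm}

\noindent{\bf Proof of Theorem \ref{t:dcc}}

\vspace{2mm}

A decreasing sequence of volumes is bounded. By Proposition \ref{p:compare} it has two terms with $i<j$ and $v_i\leq v_j$, so it is not strictly decreasing. \qed

\vspace{3mm}

\noindent{\bf Proof of Theorem \ref{t:main}}

\vspace{2mm}

By the equality case of Proposition \ref{p:compare}, the orbifolds with volume $v$ and $b_2^+\leq b$ fall into finitely many numerical classes. Fix one of them. It determines the number of branch curves and the orders of their generic isotropy groups. It also determines $K^2$, and so bounds $b_2^-(Y)\leq4+5b-K^2$. This bounds the number of resolution spheres, and hence the number of isolated singular points.

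A resolution sphere $D$ which is not in $B$ satisfies $0=K\cdot D+B\cdot D$. So it has square $-2$ and is disjoint from $B$. Such spheres therefore lie over rational double points which are on no branch curve. These points have bounded Milnor number, so their isotropy groups have bounded order.

Near the support of $B$, the structure $J$ is integrable. The numerical class determines the arithmetic genera and the intersection numbers of the components. So the support of $B$ has a bounded number of singular points, of bounded $\delta$-invariant. They belong to finitely many equisingularity types, and there are finitely many possibilities for the weighted dual graph of a minimal embedded resolution of $B$.

The isotropy group of a point $x$ is the orbifold fundamental group of its link. This is the local fundamental group of the complement of $x$ and the branch curves, modulo the $m$-th power of a meridian of each branch of multiplicity $m$. By the plumbing description of the link (cf. \cite{Mu}), it is determined by the part of the graph lying over $x$ and the multiplicities of the branches attached to it. At a smooth point of a single branch curve it is $\Z_m$. Thus only finitely many groups occur. \qed

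\vspace{3mm}

\noindent{\bf Proof of Theorem \ref{t:balls}}

\vspace{2mm}

Flowing $\partial W$ inward along the Liouville field, we find a hypersurface in $W$ with a neighborhood symplectomorphic to that of a small round sphere in $\C^2/\Gamma$. Replace the domain $W_0\subset W$ which it bounds by the corresponding ball in $\C^2/\Gamma$. This gives a closed symplectic orbifold $X$ with a point of isotropy $\Gamma$.

Since $\s^3/\Gamma$ is a rational homology sphere, there is an orthogonal decomposition
$$
H^2(M;\R)=H^2(X;\R)\oplus H^2(W_0;\R),
$$
in which $H^2(X;\R)\cong H^2(M\setminus W_0;\R)$. The form $\omega$ is exact on $W_0$, so $K_M=[\omega]$ has no component in the second summand. Hence $X$ is canonically polarized, $K_X^2=K_M^2$, and $b_2^+(X)\leq b_2^+(M)$. Theorem \ref{t:main} now bounds $|\Gamma|$.

If $b_2^+(M)=1$, then $K_M^2=9-4b_1-b_2^-$ is one of the integers $1,\dots,9$. For $W=B_{p,q}$ we have $|\Gamma|=p^2$, and the last assertion follows. \qed

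\end{document}
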